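\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Me}{\mathcal{M}_{\mathrm{e}}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\pot}{\mathrm{pot}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
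\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Twin castles and a quantitative Giordano--Putnam--Skau theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify Cantor minimal homeomorphisms with at most countably many ergodic measures up to strong orbit equivalence with cocycles of finite Shannon entropy. A complete invariant is the dimension group together with the entropy function on the ergodic measures. In particular, two strictly ergodic Cantor systems are Shannon strongly orbit equivalent if and only if they have the same dimension group and the same topological entropy.

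For arbitrary Cantor minimal homeomorphisms, we prove the same classification with respect to almost every ergodic measure, for any prescribed distribution on these measures.

We finally show that countability is the exact limit of the first result. Every strong orbit equivalence class with uncountably many ergodic measures contains two systems which have the same entropy function and are not Shannon strongly orbit equivalent.
\end{abstract}

{\small\noindent\textbf{MSC-classification:} Primary 37A20, 37B05; Secondary 37A35.}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $T$ and $S$ be minimal homeomorphisms of Cantor sets $X$ and $Y$. A homeomorphism $\Phi\colon X\to Y$ mapping $T$-orbits onto $S$-orbits comes with two \textit{cocycles} $c_T\colon X\to\Z$ and $c_S\colon Y\to\Z$, given by
$$\Phi(Tx)=S^{c_T(x)}\Phi(x)\quad\text{and}\quad\Phi^{-1}(Sy)=T^{c_S(y)}\Phi^{-1}(y).$$
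It is a \textit{strong orbit equivalence} if each cocycle is continuous outside a single point. The classification up to this relation is due to Giordano, Putnam and Skau. It uses the dimension group $K^0(T)$, an ordered group with order unit whose definition is recalled in Section~\ref{secKR}.

\begin{theorem*}[{\cite[Theorem~2.1]{GPS}}]
The systems $T$ and $S$ are strongly orbit equivalent if and only if there is a unital order isomorphism $\theta\colon K^0(T)\to K^0(S)$.
\end{theorem*}

Such an isomorphism induces a bijection $\theta_*\colon\Me(T)\to\Me(S)$ between the sets of ergodic invariant probability measures, but it does not see their entropy. Boyle and Handelman~\cite{BH} realized every value of the entropy in the class of the dyadic odometer. Ormes~\cite{Ormes}, and Kornfeld and Ormes~\cite{KO} for countably many measures, showed that finite factors are the only constraint on the measure-theoretic dynamics within a class.

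The situation changes if we restrict the cocycles. We say that $\Phi$ is \textit{Shannon for} $\mu\in\Me(T)$ if the entropies $\HH_\mu(c_T)$ and $\HH_{\Phi_*\mu}(c_S)$ of the partitions defined by the cocycles are finite. We say that $\Phi$ is \textit{Shannon} if this holds for every $\mu\in\Me(T)$. The corresponding notion for measurable orbit equivalences is due to Kerr and Li.

\begin{theorem*}[{\cite[Theorem~A]{KL}}]
Two aperiodic probability measure-preserving transformations which are Shannon orbit equivalent have the same entropy.
\end{theorem*}

Correia~\cite{Correia} brought the two subjects together. Using his odomutants, he made the theorem of Boyle and Handelman quantitative: a strong orbit equivalence can change the entropy while its cocycles only just fail to be $\log$-integrable, a condition which would make them Shannon~\cite{CJLT}. The general problem raised in~\cite{Correia} is to decide which systems are quantitatively orbit equivalent. For two prescribed systems, positive answers have been obtained in the measurable category for odometers~\cite{KL,NP} and, most recently, for all rank-one systems~\cite{CP}. These systems have zero entropy, and the results of~\cite{NP,CP} give a much stronger integrability than the Shannon condition. In this paper we address the problem for Shannon strong orbit equivalence, with no restriction on rank or entropy.

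\paragraph{A quantitative Giordano--Putnam--Skau theorem.}
The two theorems above give two obstructions to Shannon strong orbit equivalence. We prove that there is no other when the ergodic measures are at most countably many.

\begin{theoremletter}\label{thA}
Let $T$ and $S$ be Cantor minimal homeomorphisms with at most countably many ergodic measures. The following are equivalent:
\begin{enumerate}
\item there is a Shannon strong orbit equivalence between $T$ and $S$;
\item there is a unital order isomorphism $\theta\colon K^0(T)\to K^0(S)$ such that $\h_{\theta_*\mu}(S)=\h_\mu(T)$ for every $\mu\in\Me(T)$.
\end{enumerate}
Moreover, every such $\theta$ is induced by a Shannon strong orbit equivalence.
\end{theoremletter}

Infinite entropy is allowed. For strictly ergodic systems, the invariant reduces to the pair $(K^0(T),\h_{\mathrm{top}}(T))$. For instance, the strong orbit equivalence class of the dyadic odometer splits into exactly one Shannon class for each entropy value in $[0,+\infty]$, and the odometer and the odomutants of~\cite[Theorem~C]{Correia} form a complete list of representatives. Theorem~\ref{thA} also shows that Shannon strong orbit equivalence is transitive on the systems it covers, which is not apparent from the definition.

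\begin{remark}
By~\cite{Ormes}, every aperiodic ergodic transformation has a strictly ergodic model in the strong orbit equivalence class of a fixed Sturmian subshift. Theorem~\ref{thA} therefore contains the converse of the theorem of Kerr and Li for ergodic transformations. An earlier result in this spirit, for a different restricted orbit equivalence, is Rudolph's entropy-preserving Dye theorem~\cite{Rudolph}. In Theorem~\ref{thA} neither model can be chosen, and no error on a set of small measure can be left uncorrected.
\end{remark}

\paragraph{Arbitrary Cantor minimal homeomorphisms.}
Theorem~\ref{thA} is the case of the following statement in which $\xi$ charges every ergodic measure.

\begin{theoremletter}\label{thB}
Let $T$ and $S$ be Cantor minimal homeomorphisms, $\theta\colon K^0(T)\to K^0(S)$ a unital order isomorphism and $\xi$ a Borel probability measure on $\Me(T)$. The following are equivalent:
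\begin{enumerate}
\item $\theta$ is induced by a strong orbit equivalence which is Shannon for $\xi$-almost every $\mu$;
\item $\h_{\theta_*\mu}(S)=\h_\mu(T)$ for $\xi$-almost every $\mu$.
\end{enumerate}
\end{theoremletter}

We build the orbit equivalence from nested tilings of the orbits of $T$ and $S$ with the same combinatorics, which we call \textit{twin castles}. To pass from one to the next, we have to permute tiles. The entropy of this permutation is governed by the gap between the entropy of the partition into types of tiles and the entropy of the process which it generates. We prove this with the Poisson coupling that Popov and Teixeira~\cite{PT} call soft local times. As in Ornstein theory, equality of the entropies then allows us to make the next gap small.

The main difficulty is topological. Paired tiles must contain \textit{exactly} the same number of smaller tiles of each type, so they cannot in general be orbit intervals. On the other hand, the gap is paid once for each boundary point of a tile, and it may decay arbitrarily slowly with the size of the tiles. We therefore need arbitrarily large tiles, of prescribed content, made of a \textit{bounded} number of intervals whose relative positions carry little entropy. We obtain them from a version of necklace splitting~\cite{Alon} with control on the positions, based on a theorem of Stromquist and Woodall~\cite{SW}.

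\paragraph{Optimality of the countability assumption.}
One cannot replace ``almost every'' by ``every'' in Theorem~\ref{thB}. In fact the conclusion of Theorem~\ref{thA} fails in each class which it does not cover.

\begin{theoremletter}[See Theorem~\ref{thCbis}]\label{thC}
Let $T_0$ be a Cantor minimal homeomorphism with uncountably many ergodic measures. Its strong orbit equivalence class contains two systems which satisfy the second condition of Theorem~\ref{thA} but not the first.
\end{theoremletter}

Hence the entropy function is a complete invariant of Shannon strong orbit equivalence within a strong orbit equivalence class if and only if this class has at most countably many ergodic measures. The obstruction in Theorem~\ref{thC} is the scale at which the entropy of each measure becomes visible, as in Downarowicz's theory of entropy structures~\cite{Down}.

\begin{question}
What is a complete invariant when there are uncountably many ergodic measures? Does Theorem~\ref{thA} hold for topological orbit equivalence, with the dimension group taken modulo infinitesimals?
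\end{question}

\paragraph{Outline of the paper.}
Section~\ref{secPrel} contains preliminaries and Section~\ref{secCastles} introduces twin castles. Theorems~\ref{thA} and~\ref{thB} are proved in Section~\ref{secB}, and Theorem~\ref{thC} in Section~\ref{secC}. The three combinatorial lemmas on which the construction relies involve no dynamics, and are gathered in Appendix~\ref{secApp}.

\section{Preliminaries}\label{secPrel}

\subsection{Entropy}

We refer to~\cite{Down} for the standard theory. Let $\psi(t)=t\log(e/t)$ for $t\in[0,1]$. This function is increasing, concave and subadditive. If $\mu$ has total mass at most $1$ and $f$ is a measurable map from a set $E$ to a countable set, we put
$$\cH_\mu(f;E)=\sum_j\psi\big(\mu(E\cap\{f=j\})\big)=\psi(\mu(E))+\mu(E)\HH_{\mu_E}(f),$$
where $\mu_E$ is the conditional measure. A \textbf{code} is a function $w$ with values in $[0,+\infty]$ such that $\sum_je^{-w(j)}\leq1$. The two formulas and Gibbs' inequality give the following properties.
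\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $\cH_\mu(f;E)$ is non-decreasing and countably subadditive in $E$, concave in $\mu$, and at least $\psi(\mu(E))$. If $f$ is a function of $(f_1,f_2)$, then $\cH_\mu(f;E)\leq\cH_\mu(f_1;E)+\cH_\mu(f_2;E)$.
\item\label{H2} Let $\delta=\mu(E)$. For every code $w$, we have $\cH_\mu(f;E)\leq\psi(\delta)+\int_Ew(f)\,\mathrm{d}\mu$. The integral can be replaced by $\delta\log N$ if $f$ takes at most $N$ values. It can be replaced by $2\delta\log(2C/\delta)$ if $f$ takes positive integer values and $\int_Ef\,\mathrm{d}\mu\leq C$ (use $w(j)=\log(2j^2)$).
\end{enumerate}

Given a partition $\cP$ of $X$ and $E\subset X$, we denote by $\cP|_E$ the partition made of $X\setminus E$ and the sets $P\cap E$ for $P\in\cP$. An \textbf{orbit interval} of length $r$ is a sequence $x,Tx,\ldots,T^{r-1}x$. Its $\cP$\textbf{-name} is the list of the atoms which it visits.

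\begin{lemma}\label{lemEntropy}
Let $(T,\mu)$ be ergodic and aperiodic, $\cP$ a finite partition and $h=\h_\mu(T,\cP)$.
\begin{enumerate}
\item Let $\zeta>0$. For every $r$, there is a set of at most $(r+1)e^{r(h+\zeta)}$ names of length $r$, called \textbf{typical}, in which the frequency of each atom is within $\zeta$ of its measure, such that the following holds. For almost every $x$, all sufficiently long orbit intervals containing $x$ have a typical name.
\item If $\mu(E_n\triangle TE_n)\to0$, then $\h_\mu(T,\cP|_{E_n})=\mu(E_n)h+o(1)$.
\item If $(S,\nu)$ is ergodic and aperiodic, $\h_\nu(S)=\h_\mu(T)$, and $\cQ$ is a finite partition for $S$, then $\cP$ and $\cQ$ have finite refinements $\cP'$ and $\cQ'$ with $\h_\mu(T,\cP')=\h_\nu(S,\cQ')$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemEntropy}]
(1) Call a name typical if it has the required frequencies and is a concatenation $w'w''$ with $\mu(w')\mu(w'')\geq e^{-r(h+\zeta)}$. There are at most $e^{r(h+\zeta)}$ such names for each position of the cut. Cut an orbit interval at $x$, and apply the ergodic theorem and the Shannon--McMillan--Breiman theorem to $T$ and $T^{-1}$.

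(2) Fix $r$ and write $\cP^r=\bigvee_{i=0}^{r-1}T^{-i}\cP$. The partitions $(\cP|_{E_n})^r$ and $\cP^r|_{E_n}$ agree outside a set of measure $o(1)$. Hence, by~\ref{H2},
$$r\,\h_\mu(T,\cP|_{E_n})\leq2+\int_{E_n}-\log\mu(\cP^r(x))\,\mathrm{d}\mu(x)+o(1).$$
The convergence in $\mathrm{L}^1$ of $-\frac1r\log\mu(\cP^r(x))$ to $h$ gives the upper bound. The lower bound follows from the upper bound for $X\setminus E_n$, since $\cP|_{E_n}\vee\cP|_{X\setminus E_n}$ refines $\cP$.

(3) If the entropy is finite, join $\cP$ and $\cQ$ with finite generators given by Krieger's theorem. Otherwise, assume for instance that $h\leq\h_\nu(S,\cQ)$ and choose a finite partition $\mathcal R$ with $\h_\mu(T,\mathcal R)\geq\h_\nu(S,\cQ)$. Take an increasing family of sets with $\mu(E_s)=s$, and apply the intermediate value theorem to $s\mapsto\h_\mu(T,\cP\vee\mathcal R|_{E_s})$.
\end{proof}

\subsection{Kakutani--Rokhlin partitions, dimension groups}\label{secKR}

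Let $T$ be a minimal homeomorphism of a Cantor set $X$, and fix $x_0\in X$. Invariant measures are atomless and have full support. A \textbf{Kakutani--Rokhlin partition} (KR partition) is a clopen partition $\cK=\{T^iB_b\mid b\in\mathcal B,\ 0\leq i<r_b\}$ such that each $T^{r_b}B_b$ is contained in the \textbf{base} $B=\bigcup_bB_b$. We always require $x_0\in B$. The atoms with a given $b$ form a \textbf{tower} of height $r_b$. The orbit intervals of length $r_b$ starting in $B_b$ are its \textbf{columns}. Every clopen neighbourhood $B$ of $x_0$ is the base of arbitrarily fine KR partitions, and the heights tend to infinity as $B$ shrinks to $x_0$ (see~\cite{HPS}).

The \textbf{dimension group} $K^0(T)$ is the quotient of $C(X,\Z)$ by the coboundaries $g-g\circ T$, for $g\in C(X,\Z)$. Its positive elements are the classes of non-negative functions. We write $[U]$ for the class of the indicator of a clopen set $U$. The order unit is $[X]$. If $g$ is constant on the base of a KR partition, then $g-g\circ T$ sums to zero along each column. Conversely, a function in $C(X,\Z)$ which sums to zero along each column is a coboundary. The next lemma is classical (see~\cite{GPS,GW}).

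\begin{lemma}\label{lemSplit}
If $[U]=g_1+\ldots+g_r$ with all $g_i\geq0$, then $U$ has a clopen partition with $[U_i]=g_i$. If all $g_i$ are non-zero, we can prescribe which pieces contain two given distinct points of $U$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemSplit}]
Write $1_U=f_1+\ldots+f_r+g-g\circ T$, where $f_i\geq0$ represents $g_i$. Take a KR partition such that $g$ is constant on the base, and $1_U$ and the $f_i$ are constant on the atoms. In each tower, give $U_i$ as many atoms contained in $U$ as the sum of $f_i$ along a column. To move a point into $U_i$, use minimality to exchange a small clopen neighbourhood of it with a translate contained in $U_i$, both avoiding the other point.
\end{proof}

Write $x\sim x'$ if $x$ and $x'$ lie in the same orbit, except when one of them is $T^ix_0$ with $i\geq0$ and the other is $T^jx_0$ with $j<0$. An injective map $\gamma(x)=T^{k(x)}x$ defined on a clopen set is \textbf{admissible} if its \textbf{exponent} $k$ is continuous and $\gamma(x)\sim x$ for all $x$. Such a map preserves invariant measures and classes in $K^0(T)$. By compactness, $x$ and $\gamma(x)$ always lie in the same column of a KR partition, provided that its base is small enough.

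\begin{lemma}\label{lemExact}
Let $\mu$ be a $T$-invariant probability measure and $U,V$ clopen sets with $[U]=[V]$. There is an admissible bijection $U\to V$ whose exponent satisfies $\cH_\mu(k;U)\leq14\,\psi(\mu(U))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemExact}]
Write $1_U-1_V=g-g\circ T$. Let $B_0$ be a clopen neighbourhood of $x_0$ on which $g$ is constant, and let $N$ be such that each orbit interval of length $N$ meets $B_0$. Cover $B_0$ by finitely many clopen subsets with return times at least $N$, the first one containing $x_0$. Go through these sets, keeping the points at orbit distance at least $N$ from those already kept. This gives a clopen set $B\subset B_0$ containing $x_0$, with return times between $N$ and $3N$.

Take a KR partition with base $B$ such that $U$ and $V$ are unions of atoms. Each column contains as many points of $U$ as of $V$. Match them with Lemma~\ref{lemShift}, applied in $\{0,\ldots,3N-1\}$ with one pair of sets per tower and weights $\mu(B_b)$. By concavity and $N\mu(B)\leq1$, the resulting code satisfies
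$$\int_Uw(k)\,\mathrm{d}\mu\leq18N\mu(B)\,\psi\Big(\frac{\mu(U)}{3N\mu(B)}\Big)\leq6\mu(U)\log\frac{3e}{\mu(U)}.$$
We conclude with~\ref{H2}.
\end{proof}

\subsection{Strong orbit equivalence}\label{secSOE}

Given a unital order isomorphism $\theta\colon K^0(T)\to K^0(S)$, the formula $\theta_*\mu(V)=\mu(\theta^{-1}[V])$ defines an affine homeomorphism between the simplices of invariant probability measures. A homeomorphism $\Phi$ \textbf{induces} $\theta$ if $\theta[U]=[\Phi(U)]$ for all clopen sets $U$. In this case $\theta_*=\Phi_*$.

Every strong orbit equivalence induces such an isomorphism. Indeed, assume that $\Phi$ is the identity and that $c_S$ is continuous outside $z$. Up to an additive constant, every $g\in C(X,\Z)$ is an integer combination of indicators of clopen sets $W\not\ni Sz$ such that $c_S$ is constant on $S^{-1}W$. So $g-g\circ S$ is a $T$-coboundary, and by symmetry $S$ and $T$ have the same coboundaries.

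\section{Twin castles}\label{secCastles}

In this section and the next one, we fix Cantor minimal homeomorphisms $(X,T)$ and $(Y,S)$, points $x_0\in X$ and $y_0\in Y$, and a unital order isomorphism $\theta\colon K^0(T)\to K^0(S)$. The points $x_0$, $T^{-1}x_0$, $y_0$ and $S^{-1}y_0$ are called \textbf{marked}. For $\mu\in\Me(T)$, the letter $\nu$ always stands for $\theta_*\mu$.

\subsection{Definitions}

\begin{definition}
Let $A$ be a finite set of \textbf{letters} and, for $a\in A$, let $F_a$ be a finite set with a distinguished element $0$. A \textbf{castle} in $X$ with model $(F_a)_{a\in A}$ consists of non-empty clopen sets $P_a$ and admissible maps $\phi^X_{a,f}\colon P_a\to X$, for $f\in F_a$, whose images partition $X$ and such that $\phi^X_{a,0}$ is the identity.

The image of $\phi^X_{a,f}$ is the \textbf{level} of \textbf{index} $(a,f)$. For $x\in P_a$, the set $\{\phi^X_{a,f}(x)\mid f\in F_a\}$ is a \textbf{tile}, with \textbf{root} $x$ and letter $a$. The \textbf{offset} $o_X(x')$ of a point $x'$ of this tile is defined by $x'=T^{o_X(x')}x$.

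A \textbf{twin castle} $\cC$ is a pair of castles $(P_a,\phi^X_{a,f})$ in $X$ and $(Q_a,\phi^Y_{a,f})$ in $Y$, with the same model, such that:
\begin{itemize}
\item $\theta[P_a]=[Q_a]$ for every $a\in A$;
\item $x_0$ and $y_0$ lie in levels of the same index, and so do $T^{-1}x_0$ and $S^{-1}y_0$.
\end{itemize}
\end{definition}

The \textbf{trivial} twin castle has one level on each side. A twin castle $\cC'$ \textbf{refines} $\cC$ if each set $F_{a'}$ of its model is a disjoint union of sets $\{j\}\times F_{a_j}$, with $a_j\in A$, in such a way that, on both sides, $\phi_{a',(j,0)}$ takes its values among the roots of letter $a_j$ and $\phi_{a',(j,f)}=\phi_{a_j,f}\circ\phi_{a',(j,0)}$.

An index $(a,f)$ is $T$\textbf{-closed} if $T\phi^X_{a,f}=\phi^X_{a,f'}$ for some $f'\in F_a$. In this case we define a continuous function $d_T$ on the level of index $(a,f)$ in $Y$: its value at $\phi^Y_{a,f}(y)$ is the integer $d$ such that
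$$\phi^Y_{a,f'}(y)=S^d\phi^Y_{a,f}(y).$$
We define in the same way $T^{-1}$-closed, $S$-closed and $S^{-1}$-closed indices, and a function $d_S$ on the $S$-closed levels in $X$. Passing to a refinement extends $d_T$ and $d_S$.

An index is a \textbf{port} if it fails to be closed for at least one of $T,T^{-1},S,S^{-1}$. We denote by $k_a$ the number of ports $(a,f)$, and by $\partial X$ and $\partial Y$ the unions of the levels indexed by ports. If the index of $x$ is not $T$-closed, then the index of $Tx$ is not $T^{-1}$-closed, so both points lie in $\partial X$.

\subsection{From twin castles to a strong orbit equivalence}

If $\cC'$ refines $\cC$, with associated functions $d'_T$ and $d'_S$, the \textbf{cost} of the refinement is the finite quantity
$$\cost_\mu(\cC,\cC')=\cH_\nu(d'_T;\dom d'_T\setminus\dom d_T)+\cH_\mu(d'_S;\dom d'_S\setminus\dom d_S).$$
We say that $\cC$ is $\eps$\textbf{-fine in} $X$ if its levels in $X$ have diameter less than $\eps$, and if $Tx$ is within $\eps$ of $x_0$ whenever the index of $x$ is not $T$-closed. The definition in $Y$ is symmetric. The following is a form of the intertwining argument of~\cite{GPS,GW}.

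\begin{proposition}\label{propLimit}
Let $(\cC_i)_{i\geq0}$ be a refining sequence of twin castles, with $\cC_0$ trivial. Assume that $\cC_i$ is $2^{-i}$-fine in $X$ for odd $i$, and in $Y$ for even $i\geq2$. Then $\theta$ is induced by a strong orbit equivalence such that, for every $\mu\in\Me(T)$,
$$\HH_\mu(c_T)+\HH_\nu(c_S)\leq\sum_{i\geq0}\cost_\mu(\cC_i,\cC_{i+1}).$$
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{propLimit}]
Sending a point to the sequence of its indices identifies both $X$ and $Y$ with the inverse limit of the sets of indices. We get a homeomorphism $\Phi\colon X\to Y$ which maps each level onto the level of the same index. Since every clopen set is a union of levels, $\Phi$ induces $\theta$. The definition of a refinement gives $\Phi\phi^X_{a,f}=\phi^Y_{a,f}\Phi$ at each stage.

Every $x\neq T^{-1}x_0$ eventually lies in a $T$-closed level, and on this level $\Phi(Tx)=S^{d_T(\Phi x)}\Phi(x)$. Moreover $\Phi(x_0)=y_0$ and $\Phi(T^{-1}x_0)=S^{-1}y_0$. Thus $c_T$ is defined everywhere and is continuous outside $T^{-1}x_0$. The same holds for $c_S$, so $\Phi$ is a strong orbit equivalence. The domains of $d_T$ and $d_S$ are empty for $\cC_0$ and exhaust the spaces up to one point, so the inequality follows from~\ref{H1}.
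\end{proof}

\subsection{The potential of a twin castle}

We now define the quantity which will bound the cost of the next refinement. Let $\mu\in\Me(T)$ and $p_a=\mu(P_a)=\nu(Q_a)$. For a non-empty subset $G\subset A$, let $\cP_G$ be the partition of $X$ into the sets $P_a$, for $a\in G$, and the complement of their union. We define $\cQ_G$ likewise and we set
\begin{gather*}
\rho=\sum_{a\in G}p_a,\qquad k_G=\max_{a\in G}k_a,\qquad\Lambda=\log\frac{e|G|}{\rho},\\
D=\max\big\{\HH_\mu(\cP_G)-\h_\mu(T,\cP_G),\ \HH_\nu(\cQ_G)-\h_\nu(S,\cQ_G)\big\},\qquad\Gamma=\sqrt{(D+\rho)\rho\Lambda}.
\end{gather*}
Note that $\HH_\mu(\cP_G)=\HH_\nu(\cQ_G)\leq\rho\Lambda$ and $\Gamma\geq\rho$.

\begin{definition}
The \textbf{potential} of $\cC$ is $\pot_\mu(\cC)=\min_G\pot_\mu(\cC,G)$, where
$$\pot_\mu(\cC,G)=k_G\Gamma+\sum_{a\notin G}k_a\psi(p_a)+\cH_\mu(o_X;\partial X)+\cH_\nu(o_Y;\partial Y).$$
\end{definition}

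The potential is small when the letters of $G$ form an almost independent process on both sides, the other letters are rare, and the tiles have few ports with offsets of small entropy. Cost and potential are finite Borel functions of $\mu$, and they are unchanged if we exchange the roles of $X$ and $Y$.

\section{On the existence of Shannon strong orbit equivalences}\label{secB}

In this section, we prove Theorems~\ref{thA} and~\ref{thB}. They follow from the next statement.

\begin{proposition}\label{propStep}
There is a universal constant $C_0$ with the following property. Let $\xi$ be a Borel probability measure on $\Me(T)$ such that $\h_\mu(T)=\h_\nu(S)$ for $\xi$-almost every $\mu$. For every twin castle $\cC$ and every $\eps>0$, there is a refinement $\cC'$ which is $\eps$-fine in $X$ and satisfies
$$\pot_\mu(\cC')<\eps\quad\text{and}\quad\cost_\mu(\cC,\cC')<C_0\,\pot_\mu(\cC)+\eps$$
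for all $\mu$ outside a set of $\xi$-measure less than $\eps$.
\end{proposition}

We fix $\cC$ and $\eps$. The words tile, root, letter and port refer to $\cC$ unless otherwise stated. Choose KR partitions $\cK_X$ and $\cK_Y$ such that every tile lies in a column, and such that index and offset are constant on each atom. We also require the base and the atoms of $\cK_X$ to have diameter less than $\eps$.

A \textbf{pattern} in $X$ is a finite set $F\subset\Z$ with an atom of $\cK_X$ attached to each $s\in F$. It \textbf{occurs} at $x$ if $T^sx$ lies in this atom for every $s\in F$. We only consider patterns which occur and whose occurrences $\{T^sx\mid s\in F\}$ are unions of tiles. The decomposition of $F$ into tiles and the indices of its points do not depend on the occurrence. Patterns in $Y$ are defined in the same way.

\begin{definition}
A \textbf{packing} $\cD$ is given by a finite set $A'$ and, for each $t\in A'$:
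\begin{itemize}
\item a pattern $F^X_t$ in $X$ which is a union of columns of $\cK_X$, and a pattern $F^Y_t$ in $Y$;
\item a bijection $\sigma_t\colon F^X_t\to F^Y_t$ which maps tiles onto tiles and preserves indices, where $0$ is a root and $\sigma_t(0)=0$;
\item Borel sets $P_t\subset X$ and $Q_t\subset Y$ of points at which these patterns occur.
\end{itemize}
We require the sets $T^sP_t$, for $t\in A'$ and $s\in F^X_t$, to be pairwise disjoint, and likewise in $Y$. The packing is \textbf{clopen} if $P_t$ and $Q_t$ are clopen, $\theta[P_t]=[Q_t]$, and no orbit interval spanned by one of these occurrences contains a marked point.
\end{definition}

With the maps $\phi^X_{t,s}=T^s$ and $\phi^Y_{t,s}=S^{\sigma_t(s)}$, a packing is a Borel refinement of $\cC$ whose levels need not cover the spaces. When $\mu(P_t)=\nu(Q_t)$ for all $t$, the formulas of Section~\ref{secCastles} define $\cost_\mu(\cC,\cD)$ and $\pot_\mu(\cD,G)$. For fixed patterns and bijections, these quantities depend continuously on the sets $P_t$ and $Q_t$, for the distance given by the measure of the symmetric difference.

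\subsection{A packing for one ergodic measure}

\begin{proposition}\label{propPacking}
Let $\mu\in\Me(T)$ satisfy $\h_\mu(T)=\h_\nu(S)$, and let $0<\eta<1$. There is a packing $\cD$, with $\mu(P_t)=\nu(Q_t)$ for all $t\in A'$, which covers a measure greater than $1-\eta$ and satisfies
$$\pot_\mu(\cD,A')<\eta\quad\text{and}\quad\cost_\mu(\cC,\cD)<C_0\,\pot_\mu(\cC)+\eta,$$
where $C_0$ is a universal constant.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{propPacking}]
Let $G$ realize the minimum defining $\pot_\mu(\cC)$, with its quantities $\rho,\Lambda,D,\Gamma$. We set
$$\lambda=\Gamma/\rho\geq1,\qquad L=e^{1+\lambda},\qquad K=\lceil L^4\rceil.$$
By Lemma~\ref{lemEntropy}(3), $\cK_X$ and $\cK_Y$ have finite Borel refinements $\cP'$ and $\cQ'$ with $\h_\mu(T,\cP')=\h_\nu(S,\cQ')$. We denote this number by $h'$. Let $R$ and $M$ be given by Lemma~\ref{lemNecklace} for $|A|+1$ colours and the error $\eta/2$.

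Take an integer $J\geq2M+2$ and put $J'=J-2M-1$. Finally let $n=J\ell$, where $\ell$ is a large multiple of $K$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $\ell\to\infty$, with everything else fixed, including $J$. We write $\eps_J$ for any quantity such that $\lim_{J\to\infty}\limsup_{\ell\to\infty}|\eps_J|=0$.

\medskip\noindent\textit{Step 1: large sets with prescribed content.}
For $m$ large enough in terms of $n$, there is a Borel Rokhlin tower of height $Rmn$ and measure $1-o(1)$ such that, along each of its fibres, the frequency of each atom of $\cP_A$ is within $1/n$ of its measure. We view the $\cP_A$-name of a random fibre as a colouring of $[0,Rm)$, the position $s$ colouring $[s/n,(s+1)/n)$, and we apply Lemma~\ref{lemNecklace}.

In each share $\tau$, we keep the columns of $\cK_X$ which it contains entirely, and we place the origin at the position $nj(\tau)$. This gives a finite subset of $\Z$ labelled by atoms of $\cP'$. We denote such a labelled set by $u$, its underlying set by $F_u$, and by $X_u\subset X$ the set of origins at which it is obtained. The sets $T^sX_u$, for all $u$ and $s\in F_u$, are pairwise disjoint. Passing to whole columns only removes $O(1)$ points from a share, so:
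\begin{enumerate}[label=(\alph*)]
\item\label{pa} $F_u$ is a union of at most $M$ intervals, $n-O(1)\leq|F_u|\leq n$, and $F_u$ contains $np_a+O(1)$ roots of each letter $a$;
\item\label{pb} $\sum_{s\in F_u}\rk(\lfloor s/n\rfloor)\leq Mn$.
\end{enumerate}
By~\ref{pb}, all the sets $F_u$ lie in one set of at most $Mn^2$ integers. By~\ref{pa}, there are therefore $n^{O(1)}$ possibilities for $F_u$.

We call \textbf{cells} the integer intervals $[i\ell,(i+1)\ell)$. Apply Lemma~\ref{lemEntropy}(1) to $\cP'$. The orbit intervals of length at least $\sqrt n$ whose name is not typical cover a measure $o(1)$, and this remains true if $\zeta$ tends to $0$ slowly enough with $n$. By Markov's inequality, after discarding a proportion $o(1)$ of the $u$ (for the weights $\mu(X_u)$), the subintervals of $F_u$ of this kind cover $o(n)$ points, uniformly in $u$. In particular every cell contained in $F_u$ is typical, and so are the maximal intervals of $F_u$, except for some of total length $o(n)$. Hence:
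\begin{enumerate}[label=(\alph*),start=3]
\item\label{pc} there are at most $e^{n(h'+o(1))}$ remaining $u$;
\item\label{pd} each cell contained in $F_u$ has $\ell p_a+o(\ell)$ roots of each letter $a$.
\end{enumerate}
For large $\ell$, the set $F_u$ contains at least $J'$ cells and meets at most $2J$ cells. We enumerate the cells which it meets, starting from $j=0$ with $J'$ cells contained in $F_u$, called the \textbf{main cells}. Let $\iota_u\colon F_u\to[0,2n)$ be the map which translates the $j$-th cell onto $[j\ell,(j+1)\ell)$.

The same construction in $Y$ gives labelled sets $v$, with $F_v$, $Y_v$, $\iota_v$ and another function $\rk$. Let $z_X=\sum_u\mu(X_u)$, $z_Y=\sum_v\nu(Y_v)$ and $z=\min(z_X,z_Y)$. We have
$$1-\eta/2-o(1)\leq zn\leq1+o(1)\quad\text{and}\quad zJ'\ell\leq1.$$

\medskip\noindent\textit{Step 2: pairing these sets.}
Draw $u$ with probability $\mu(X_u)/z_X$, and let $U$ be the $\cP_G$-name read along its main cells, a word of length $J'\ell$. Let $E\subset X$ be the union of all the main cells. Then $\mu(E)=z_XJ'\ell$ and $\mu(E\triangle TE)=o(1)$. Mark the points of $T^{\min F_u}X_u$ with the pair $(F_u,U)$. These marks define a partition of entropy at most $z_X\HH(U)+o(1)$, whose iterates determine $\cP_G|_E$. Lemma~\ref{lemEntropy}(2) gives
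$$\HH(U)\geq J'\ell\big(\h_\mu(T,\cP_G)-o(1)\big).$$
Together with~\ref{pd}, this shows that the law of $U$ has relative entropy at most $J'\ell(D+o(1))$ with respect to the product of copies of the distribution of $\cP_G$. The same holds for the word $V$ associated to a random $v$.

By Lemma~\ref{lemCombs}, there are a partition of each cell of $[0,J'\ell)$ into combs and a coupling of $U$ and $V$ such that, for large $\ell$,
\begin{equation}\label{eqDisc}
\frac{\E\,\disc(U,V)}{J'\ell}\leq\frac{4D}{\lambda}+\frac{3\rho}{L}+o(1)\leq\frac{4(D+\rho)}{\lambda}=\frac{4\Gamma}{\Lambda}.
\end{equation}
This coupling lifts to a coupling of $u$ and $v$. The left-hand side is linear in the coupling, so~\eqref{eqDisc} also holds for some extreme point of the polytope of couplings of $u$ and $v$. The support of an extreme point, viewed as a bipartite graph, contains no cycle: otherwise we could add and subtract a small mass alternately along the cycle. Let $A'$ be this support. By~\ref{pc},
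\begin{equation}\label{eqCard}
|A'|\leq e^{n(h'+o(1))}.
\end{equation}
For $t=(u,v)\in A'$, let $p_t$ be $z$ times its probability. We can choose Borel sets $P_t\subset X_u$ and $Q_t\subset Y_v$ of measure $p_t$, disjoint within each $X_u$ and within each $Y_v$. Given a finite set of positions for each $t$, we call \textbf{mass} the sum of their cardinalities weighted by the $p_t$.

\medskip\noindent\textit{Step 3: matching the roots.}
For each $t=(u,v)$, we transport the roots of $F_u$ and $F_v$ to $[0,2n)$ by $\iota_u$ and $\iota_v$. We match roots of the same letter in three rounds, each of which forms as many pairs as possible among the roots still available:
\begin{enumerate}[label=(\roman*)]
\item inside each comb, for the letters of $G$, in an arbitrary way;
\item inside each main cell, for every letter, by Lemma~\ref{lemShift} with $N=\ell$;
\item inside $[0,2n)$, for every letter, by Lemma~\ref{lemShift} with $N=2n$.
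\end{enumerate}
In each of the last two rounds, we apply the lemma once to the whole family of pairs of sets, with weight $p_tk_a$ for the letter $a$. Let $y_a$ be the mass of the roots of letter $a$ matched in round (ii), and $\delta$ the mass of all the roots matched in round (iii). By~\eqref{eqDisc} and~\ref{pd},
\begin{equation}\label{eqMass}
y_a\leq p_a,\qquad y:=\sum_{a\in G}y_a\leq\frac{4\Gamma}{\Lambda},\qquad\delta\leq z(n-J'\ell)+o(1)\leq\frac{2M+1}{J}+o(1).
\end{equation}

By~\ref{pa}, only $O(1)$ roots of $F_u$ remain unmatched. Delete from $F_u$ the columns of $\cK_X$ which contain one of them, and call $F^X_t$ what is left. Let $F^Y_t\subset F_v$ be the union of the tiles matched to those of $F^X_t$, and $\sigma_t$ the index-preserving bijection which extends the matching. Both sets have $n-O(1)$ points and are unions of $O(1)$ intervals. After moving the origins to a pair of matched roots, we get a packing $\cD$. It covers a measure $zn-o(1)$, which exceeds $1-\eta$ for large $\ell$.

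\medskip\noindent\textit{Step 4: the potential of $\cD$.}
By~\eqref{eqCard},
$$\HH_\mu(\cP_{A'})\leq z\log(e|A'|/z)\leq znh'+o(1).$$
The iterates of $\cP_{A'}$ determine $\cP'|_{E'}$, where $E'$ is the set covered by $\cD$ in $X$. Since $\mu(E'\triangle TE')=O(1/n)$, Lemma~\ref{lemEntropy}(2) gives $\h_\mu(T,\cP_{A'})\geq znh'-o(1)$. The same estimates hold in $Y$, with the same $h'$. So the quantities $D$ and $\Gamma$ attached to $(\cD,A')$ are $o(1)$. Each letter of $\cD$ has $O(1)$ ports. These ports cover a measure $O(1/n)$, and their offsets take $n^{O(1)}$ values. By~\ref{H2}, we get $\pot_\mu(\cD,A')=o(1)$.

\medskip\noindent\textit{Step 5: the cost.}
We keep the origins of Step 1. Let $Z=\{(t,s)\mid t\in A',\ s\in F^X_t\}$, where $(t,s)$ has mass $p_t$. Let $Z_\partial\subset Z$ be the set of points whose index in $\cC$ is a port. For $(t,s)\in Z$ with $t=(u,v)$, let $b$ be the root of the tile containing $s$, and $b'=\sigma_t(b)$. We have $\sigma_t(s)-s=\Delta(t,s)+\Omega(t,s)$, where
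\begin{align*}
\Delta(t,s)&=(\iota_vb'-\iota_ub)-(s-b)+(\sigma_t(s)-b'),\\
\Omega(t,s)&=(b'-\iota_vb')-(b-\iota_ub).
\end{align*}

We first bound $\cH(\Delta;Z_\partial)$. The last two terms of $\Delta$ are offsets of $\cC$, so together they contribute at most $\pot_\mu(\cC)$. For the first term, we split $Z_\partial$ according to the round in which $b$ was matched, and we apply~\ref{H2} to each part. Each of the three terms $\psi(\text{mass})$ is at most $\psi(\mu(\partial X))\leq\pot_\mu(\cC)$. A root of letter $a$ accounts for at most $k_a$ points of $Z_\partial$, so the integrals of the codes are bounded as follows.
\begin{itemize}
\item In round (i), there are at most $3K^2$ displacements. We get $k_G\rho\log(3K^2)\leq19k_G\rho\lambda=19k_G\Gamma$.
\item In round (ii), Lemma~\ref{lemShift}, concavity and $zJ'\ell\leq1$ give $6\sum_ak_a\psi(y_a)$. For $a\notin G$, we use $\psi(y_a)\leq\psi(p_a)$. For the other letters, concavity and~\eqref{eqMass} give
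$$\sum_{a\in G}\psi(y_a)\leq y\log\frac{e|G|}{y}=y\Lambda+y\log\frac\rho y\leq4\Gamma+\rho\leq5\Gamma.$$
\item In round (iii), Lemma~\ref{lemShift}, concavity and $2nz\leq3$ give $18\psi(\delta)\sum_ak_a=\eps_J$.
\end{itemize}
Hence, for a universal constant $C_1$,
\begin{equation}\label{eqDelta}
\cH(\Delta;Z_\partial)\leq C_1\,\pot_\mu(\cC)+\eps_J.
\end{equation}

We now turn to $\Omega$. Let $f_{\max}=\max_{a\in A}|F_a|$. The integer $b-\iota_ub-n\lfloor b/n\rfloor$ is a multiple of $\ell$ in $(-2n,n)$, so it takes at most $3J$ values. The integer $\lfloor b/n\rfloor$ is determined by $\rk(\lfloor b/n\rfloor)$. By~\ref{pb}, the integral of this rank over $Z$ is at most $f_{\max}Mzn\leq2f_{\max}M$, a bound which does not depend on $J$. The same holds for $b'$. By~\ref{H2}, and since $(\log J)/J\to0$,
\begin{equation}\label{eqOmega}
\cH(\Omega;Z')=\eps_J\quad\text{whenever }Z'\subset Z\text{ has mass at most }2f_{\max}\delta+o(1).
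\end{equation}

The new part of the domain of $d_T$ corresponds to the points $(t,s)\in Z$ such that $s+1\in F^X_t$ and the index of $s$ in $\cC$ is not $T$-closed. Both $(t,s)$ and $(t,s+1)$ then lie in $Z_\partial$, and the new value of $d_T$ is
$$\sigma_t(s+1)-\sigma_t(s)=1+\big(\Delta(t,s+1)-\Delta(t,s)\big)+\big(\Omega(t,s+1)-\Omega(t,s)\big).$$
Suppose that the roots of $s$ and $s+1$ lie in the same cell, and that neither was matched in round (iii). Their partners then also lie in a common cell, so the last bracket vanishes. Tiles have bounded diameter in their orbits, so the two roots can only lie in different cells when $s$ is within $O(1)$ of a multiple of $\ell$. This concerns a mass $o(1)$. The last bracket is thus zero outside a set of mass at most $2f_{\max}\delta+o(1)$.

By~\ref{H1}, \eqref{eqDelta} and~\eqref{eqOmega}, the contribution of $d_T$ to the cost is at most $(2C_1+1)\pot_\mu(\cC)+\eps_J$. The new values of $d_S$ are the integers $\sigma_t^{-1}(s'+1)-\sigma_t^{-1}(s')$. The same argument applies to them, with the two points $\sigma_t^{-1}(s')$ and $\sigma_t^{-1}(s'+1)$ in place of $s$ and $s+1$, and the roots $b'$ in place of the roots $b$. We conclude with $C_0=4C_1+2$, taking first $J$ and then $\ell$ large enough.
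\end{proof}

\subsection{From Borel packings to twin castles}

Given a probability measure $\xi$ on $\Me(T)$, we write $\bar\mu=\int\mu\,\mathrm{d}\xi(\mu)$ and $\bar\nu=\theta_*\bar\mu$.

\begin{lemma}\label{lemClopen}
Let $\cD$ be a packing such that $\mu(P_t)=\nu(Q_t)$ for all $t$ and $\xi$-almost every $\mu$. We can turn $\cD$ into a clopen packing by changing the sets $P_t$ and $Q_t$ on sets of arbitrarily small measure for $\bar\mu$ and $\bar\nu$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemClopen}]
Approximate $P_t$ and $Q_t$ by clopen sets of points at which the patterns occur. Remove the points whose occurrence overlaps another one. Remove also a small clopen neighbourhood of the finitely many points whose occurrence spans a marked point. All these changes are arbitrarily small, and so is $\int|\mu(P_t)-\nu(Q_t)|\,\mathrm{d}\xi$ afterwards.

It remains to equalize the classes. By Lemma~\ref{lemSplit}, there is a clopen set $W\subset X$ with $\theta[W]=[Q_t]$. Enumerate $\Z=\{j_1,j_2,\ldots\}$. At stage $i$, match each unmatched $x\in P_t$ to $T^{j_i}x$ if the latter is an unmatched point of $W$. The set $P^{(i)}$ of points of $P_t$ matched after $i$ stages is clopen, and $[P^{(i)}]\leq[W]$. No orbit contains both a point of $P_t$ and a point of $W$ which are never matched. So $\mu(P^{(i)})\to\min(\mu(P_t),\nu(Q_t))$ for every ergodic $\mu$. For large $i$, replace $P_t$ by $P^{(i)}$, and $Q_t$ by a clopen subset of class $\theta[P^{(i)}]$. These changes are small by dominated convergence.
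\end{proof}

\begin{proof}[Proof of Proposition~\ref{propStep}]
Let $\eta>0$ be small. By Proposition~\ref{propPacking} and Lemma~\ref{lemClopen} for a Dirac mass, $\xi$-almost every $\mu$ admits a clopen packing which satisfies the three strict inequalities of Proposition~\ref{propPacking}. There are countably many clopen packings. So there are clopen packings $\cD_1,\ldots,\cD_q$ and disjoint Borel sets $\mathcal M_1,\ldots,\mathcal M_q\subset\Me(T)$, of total $\xi$-measure greater than $1-\eta$, such that $\cD_i$ works for every $\mu\in\mathcal M_i$.

Let $X_i$ be the invariant Borel set of points which are generic for a measure of $\mathcal M_i$, and $Y_i$ the analogous set for $\theta_*\mathcal M_i$. Intersect the sets $P_t$ and $Q_t$ of $\cD_i$ with $X_i$ and $Y_i$, and take the union over $i$. This is a packing with $\mu(P_t)=\nu(Q_t)$ for every ergodic $\mu$, and it agrees almost everywhere with $\cD_i$ when $\mu\in\mathcal M_i$. Lemma~\ref{lemClopen} and continuity now give a clopen packing $\cD$ with the following property. For $\mu$ outside a set of $\xi$-measure less than $\eta$, it covers a measure greater than $1-\eta$ and
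\begin{equation}\label{eqGlued}
\pot_\mu(\cD,G)<\eta,\qquad\cost_\mu(\cC,\cD)<C_0\,\pot_\mu(\cC)+\eta,
\end{equation}
where $G$ is the set of letters coming from the packing $\cD_i$ such that $\mu\in\mathcal M_i$. We drop the letters for which $P_t$ is empty.

Let us complete $\cD$ to a twin castle. The uncovered part of $X$ is a clopen union of columns of $\cK_X$, of $\bar\mu$-measure at most $2\eta$. For each tower $b$ of $\cK_X$ which meets it, enumerate the tiles of a column by $j=1,2,\ldots$, with letters $a(b,j)$. Let $P_{b,j}$ be the set of roots of the $j$-th tiles in the uncovered columns of this tower. Since $\cD$ is clopen, $\theta$ maps the class of the uncovered part of $P_a$ to that of the uncovered part of $Q_a$, for each $a\in A$. By Lemma~\ref{lemSplit}, the latter set has a clopen partition into sets $Q_{b,j}$, for $a(b,j)=a$, such that
$$[Q_{b,j}]=\theta[P_{b,j}]=\theta[P_{b,1}].$$
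The marked points are uncovered, and on each side they lie in two different tiles. If the root of the tile of $x_0$ is in $P_{b,j}$, we can therefore require the root of the tile of $y_0$ to be in $Q_{b,j}$, and likewise for $T^{-1}x_0$ and $S^{-1}y_0$.

Lemma~\ref{lemExact}, applied to $\bar\nu$, gives admissible bijections $Q_{b,1}\to Q_{b,j}$ whose exponents satisfy
\begin{equation}\label{eqRest}
\cH_{\bar\nu}(k_{b,j};Q_{b,1})\leq14\,\psi(2\eta),
\end{equation}
where we take $k_{b,1}=0$. We add to $\cD$ one letter for each $b$, with sets of roots $P_{b,1}$ and $Q_{b,1}$. Its tiles in $X$ are the uncovered columns of the tower $b$, and its tiles in $Y$ are assembled from tiles of $\cC$ with these bijections. The result is a twin castle $\cC'$ refining $\cC$. Each of its levels in $X$ lies in an atom of $\cK_X$, and is $T$-closed unless this atom is the top of a tower. So $\cC'$ is $\eps$-fine in $X$.

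The number of added indices is at most the number of atoms of $\cK_X$. On each added level, the offset in $X$ is constant, and the offset in $Y$ is the sum of some $k_{b,j}$ and of an offset of $\cC$. The functions $d_T$ and $d_S$ are differences of two offsets. By~\ref{H1} and~\ref{H2}, the completion increases the left-hand sides of~\eqref{eqGlued} by at most
$$C\sum_{b,j}\cH_\nu(k_{b,j};Q_{b,1}),$$
where $C$ only depends on $\cC$ and $\cK_X$. By concavity and~\eqref{eqRest}, the integral of this quantity with respect to $\xi$ tends to $0$ with $\eta$. Markov's inequality gives the result for $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thA} and~\ref{thB}]
In Theorem~\ref{thB}, the first condition implies the second by the theorem of Kerr and Li. Assume the second. Starting from the trivial twin castle $\cC_0$, we build $\cC_i$ from $\cC_{i-1}$ by Proposition~\ref{propStep} with $\eps=2^{-i}$, exchanging the roles of $X$ and $Y$ for even $i$. By the Borel--Cantelli lemma, $\xi$-almost every $\mu$ satisfies
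$$\cost_\mu(\cC_i,\cC_{i+1})<C_02^{-i}+2^{-i-1}$$
for all large $i$. The other costs are finite, so Proposition~\ref{propLimit} gives the first condition.

Theorem~\ref{thA} follows by choosing $\xi$ with an atom at each ergodic measure, since every strong orbit equivalence induces an isomorphism of dimension groups (Section~\ref{secSOE}).
\end{proof}

\section{On the failure of the classification for uncountably many ergodic measures}\label{secC}

In this section, we prove the following form of Theorem~\ref{thC}.

\begin{theorem}\label{thCbis}
Let $T_0$ be a minimal homeomorphism of a Cantor set $X$ with uncountably many ergodic measures. There are minimal homeomorphisms $T$ and $S$ of $X$ such that:
\begin{enumerate}
\item the identity is a strong orbit equivalence between any two of $T_0$, $T$ and $S$;
\item $\h_\mu(T)=\h_\mu(S)$ for every ergodic measure $\mu$;
\item no strong orbit equivalence between $T$ and $S$ is Shannon.
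\end{enumerate}
\end{theorem}

We use the following operation, which underlies the constructions of~\cite{BH,Correia}. Let $(\cK_k)_{k\geq0}$ be a refining sequence of KR partitions for $T_0$ which generates the topology, and whose bases decrease to $x_0$. Each column of $\cK_k$ is a concatenation of columns of $\cK_{k-1}$. For each tower of $\cK_k$, $k\geq1$, choose a permutation of these columns which fixes the first and the last one. By induction, this defines a new order on every column. The associated Bratteli diagram remains properly ordered, with the same extreme paths. Its Vershik map $T_1$ is thus a minimal homeomorphism~\cite{HPS}, which we call a \textbf{reordering} of $T_0$. It has the same orbits, coboundaries and invariant measures as $T_0$, the cocycles are continuous outside $T_0^{-1}x_0$, and $T_1^{-1}x_0=T_0^{-1}x_0$.

Let $\gamma_k$ be the homeomorphism which sends the $i$-th point of each column of $\cK_k$ to its $i$-th point for the new order. We have $T_1=\gamma_kT_0\gamma_k^{-1}$ outside the tops of the towers. Moreover $\gamma_k^{\pm1}=\gamma_{k-1}^{\pm1}$ on the towers of $\cK_k$ whose permutation is trivial. So if $\mu$-almost every point lies in only finitely many towers with a non-trivial permutation, then $\gamma=\lim\gamma_k$ conjugates $(T_0,\mu)$ to $(T_1,\mu)$.

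\begin{lemma}\label{lemPositive}
Let $\alpha=\frac12\log2$. Every Cantor minimal homeomorphism $T_0$ has a reordering $T_1$ and a clopen partition $\cP$ such that $\h_\mu(T_1,\cP)\geq\alpha$ for every ergodic $\mu$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemPositive}]
For every $q$, a non-empty clopen set $U$ contains $q$ disjoint non-empty clopen sets of the same class, leaving a remainder which is arbitrarily small for all invariant measures. Indeed, in each tower of a KR partition with large heights, it suffices to distribute evenly the atoms contained in $U$.

Let $\eps_k=2^{-k-3}$, $\alpha_0=\log2$ and $\alpha_{k+1}=(1-2\eps_k)\alpha_k$, so that $\alpha_k\geq\alpha$. We build $\cK_k$ and its permutations with the following property. Apart from some towers of total measure less than $\eps_k$ for all invariant measures, the towers are grouped into families. The towers of a family have a common height $r$, bases of the same class, and pairwise different $\cP$-names for the new order, and there are at least $e^{\alpha_kr}$ of them. We start with $\cP=\cK_0$, made of towers of height one: two sets of the same class and a small remainder.

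Given $\cK_k$, take a much finer KR partition with a very small base. Each of its columns spends a proportion less than $\eps_k$ of its time outside the families. It crosses the $q$ towers of a given family the same number $N$ of times, with $N$ as large as we wish. Even with the first and last crossings of the column fixed, these crossings can be rearranged among themselves in $q^{qN(1-o(1))}$ ways as $N\to\infty$, and these give different names. So a tower of height $r$ admits at least $e^{\alpha_{k+1}r}$ orders with different names. Cut it into $\lceil e^{\alpha_{k+1}r}\rceil$ towers with bases of the same class and a small remainder, and give these towers different such orders. This defines $\cK_{k+1}$.

Assume that $h=\h_\mu(T_1,\cP)<\alpha$, and apply Lemma~\ref{lemEntropy}(1) with $\zeta<\alpha-h$. The towers of $\cK_k$ with a typical name cover a measure tending to $1$. But in a family of height $r$, whose towers all have the same measure, their proportion is at most $(r+1)e^{r(h+\zeta-\alpha)}$. This tends to $0$, a contradiction.
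\end{proof}

\begin{proof}[Proof of Theorem~\ref{thCbis}]
Let $T_1$ and $\cP$ be given by Lemma~\ref{lemPositive}. The ergodic measures form an uncountable Polish space, so they contain a Cantor set $\cN_\emptyset$. Fix a metric for the weak topology on the probability measures on $X$. We build a sequence $(\cK_k)$ of KR partitions for $T_1$ as above and, for $k\geq1$ and $s\in\{0,1\}^k$, non-empty relatively clopen sets $\cN_s\subset\cN_\emptyset$ and pairwise disjoint unions $U_s$ of towers of $\cK_k$, such that:
\begin{itemize}
\item $\cN_s$ has diameter less than $1/k$, and $\cN_{s0},\cN_{s1}$ are disjoint subsets of $\cN_s$;
\item $\mu(U_s)>1-2^{-k}$ for $\mu\in\cN_s$, and the empirical measure of each column in $U_s$ is within $1/k$ of $\cN_s$;
\item if $\kappa$ is the number of towers of $\cK_{k-1}$, then any marking of at most $\kappa+2$ points per column of $\cK_k$ with $\kappa$ symbols has entropy less than $1/k$ for every invariant measure.
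\end{itemize}
At step $k$, choose two distinct measures in each set of the previous step, and disjoint small balls around these $2^k$ measures $\mu_s$. Take $\cK_k$ with large heights and small atoms. Let $U_s$ be the union of the towers whose columns all have their empirical measure in the ball around $\mu_s$. By the ergodic theorem, we can ensure $\mu_s(U_s)>1-2^{-k}$. It remains to take for $\cN_s$ a small neighbourhood of $\mu_s$.

For $\omega\in\{0,1\}^{\mathbb N}$, let $\mu_\omega$ be the measure which lies in $\cN_s$ for every prefix $s$ of $\omega$. The map $\omega\mapsto\mu_\omega$ is a homeomorphism onto a compact set $\cN$ of ergodic measures.

To \textbf{sort} a tower of $\cK_k$ is to permute its columns of $\cK_{k-1}$, except the first and the last one, so that those from the same tower become consecutive. Let $S$ be the reordering of $T_1$ which sorts the towers of $U_s$ whenever $s$ ends with $1$. Let $T$ be the reordering which sorts them only when $s$ ends with $1$ and contains an even number of $1$'s. The first assertion holds.

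\begin{claim*}
Let $\cQ$ be a clopen partition and $\eps>0$. The following holds for all large $k$. If $T'\in\{T,S\}$ sorts $U_s$, where $s$ is the prefix of length $k$ of $\omega$, then $\h_{\mu_\omega}(T',\cQ)<\eps$.
\end{claim*}

\begin{proof}[Proof of the claim]
For large $k$, the partition $\cK_{k-1}$ refines $\cQ$. A sorted column consists of at most $\kappa+2$ runs, each of which repeats one tower of $\cK_{k-1}$. In $U_s$, mark the first point of each run with this tower. Along a $T'$-orbit, the marks and $\cQ|_{X\setminus U_s}$ determine the $\cQ$-name. Hence $\h_{\mu_\omega}(T',\cQ)\leq1/k+\HH_{\mu_\omega}(\cQ|_{X\setminus U_s})$, which is uniformly small since $\mu_\omega(X\setminus U_s)<2^{-k}$.
\end{proof}

If $\omega$ contains infinitely many $1$'s, the claim gives $\h_{\mu_\omega}(T)=\h_{\mu_\omega}(S)=0$. For any other ergodic measure $\mu$, almost every point lies in only finitely many sorted towers. This follows from the Borel--Cantelli lemma if $\mu\in\cN$, and from the convergence of empirical measures to $\mu$ if $\mu\notin\cN$. Then $(T,\mu)$ and $(S,\mu)$ are both conjugate to $(T_1,\mu)$. This proves the second assertion. It also shows that all the ergodic measures of zero entropy lie in $\cN$.

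Assume that $\Phi$ is a Shannon strong orbit equivalence from $T$ to $S$. By the theorem of Kerr and Li, $\Phi_*\mu_\omega\in\cN$ whenever $\omega$ contains infinitely many $1$'s. By density, $\Phi_*$ injects $\cN$ into $\cN$. Let $S'=\Phi^{-1}S\Phi$ and $c=c_T$, so that $Tx=S'^{c(x)}x$. Only finitely many $\omega$ have no $1$ beyond a given position. The claim for $S$ and the injectivity of $\Phi_*$ therefore give, for every clopen partition $\cQ$,
\begin{equation}\label{eqFinite}
\h_{\mu_\omega}(S',\cQ)<\alpha/3\quad\text{for all but finitely many }\omega.
\end{equation}

The boundaries of the level sets of $c$ contain at most one point. So $\omega\mapsto\HH_{\mu_\omega}(c\mid\cK_j)$ is a sum of non-negative continuous functions, and it is lower semicontinuous. It tends to $0$ pointwise as $j\to\infty$, because $\HH_{\mu_\omega}(c)$ is finite. By Baire's theorem, there are an integer $j$ and a word $s$ such that
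$$\HH_{\mu_\omega}(c\mid\cK_j)\leq\alpha/3\quad\text{for every }\omega\text{ with prefix }s.$$
Extending $s$, we assume that it contains an even number of $1$'s and that its length $k$ is large. Let $\omega=s0^n10^\infty$, with $n\geq0$ arbitrary. No prefix of $\omega$ longer than $s$ is sorted by $T$. So the conjugacy $\gamma$ from $(T_1,\mu_\omega)$ to $(T,\mu_\omega)$ satisfies $\gamma^{-1}=\gamma_k^{-1}$ outside a set of measure at most $2^{-k}$. Since $\h_{\mu_\omega}(T,\gamma\cP)\geq\alpha$ and $|\cP|$ is fixed, a large enough $k$ ensures $\h_{\mu_\omega}(T,\gamma_k\cP)\geq2\alpha/3$ for all $n$.

Let $\cQ=\cK_j\vee\gamma_k\cP$, a clopen partition which does not depend on $n$. Let $\mathcal F$ be the $\sigma$-algebra generated by the $S'$-iterates of $\cQ$ and $c$. Every power of $T$ is a power of $S'$ with an $\mathcal F$-measurable exponent. Thus $\mathcal F$ is $T$-invariant and both cocycles are $\mathcal F$-measurable. The corresponding factors of $T$ and $S'$ are ergodic, and they are atomless since the first has positive entropy. They are Shannon orbit equivalent, so they have the same entropy by the theorem of Kerr and Li. We get
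$$2\alpha/3\leq\h_{\mu_\omega}(T,\cQ)\leq\h_{\mu_\omega}(S',\cQ\vee c)\leq\h_{\mu_\omega}(S',\cQ)+\HH_{\mu_\omega}(c\mid\cQ)\leq\h_{\mu_\omega}(S',\cQ)+\alpha/3.$$
This holds for infinitely many $\omega$ and contradicts~\eqref{eqFinite}.
\end{proof}

\appendix
\section{Three combinatorial lemmas}\label{secApp}

\subsection{Matching with few displacements}

\begin{lemma}\label{lemShift}
Let $(E_i,F_i)_{i\in I}$ be a finite family of pairs of subsets of $\{0,\ldots,N-1\}$, with weights $\lambda_i\geq0$, and let $z_i=\min(|E_i|,|F_i|)$. There are a code $w$ on $\Z$ and bijections $\pi_i$ from a subset of $E_i$ of cardinality $z_i$ to a subset of $F_i$ such that
$$\sum_i\lambda_i\sum_{s\in\dom\pi_i}w(\pi_i(s)-s)\leq6N\sum_i\lambda_i\,\psi(z_i/N).$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemShift}]
Let $r_1,r_2,\ldots$ be independent and uniform in $\Z/N\Z$. At time $t$, match every unmatched $s\in E_i$ to $s+r_t\bmod N$ if the latter is an unmatched point of $F_i$. Almost surely, this forms $z_i$ pairs. For $|j|<N$, let $w(j)=\log(4t^2)$, where $t$ is the first time at which $r_t\equiv j$. For the other $j$, let $w(j)=+\infty$. This is a code since $\sum_t2/(4t^2)<1$.

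Fix $i$ with $z_i>0$, and let $Ny_t$ be the expected number of pairs which remain to be formed after time $t$. When $z$ pairs remain, the next step forms at least $z^2/N$ of them on average. By Jensen's inequality, $y_{t+1}\leq y_t-y_t^2$, so $y_t\leq1/(t+1/y_0)$. The expected sum of the logarithms of the matching times is thus
$$N\sum_{t\geq1}y_t\log\Big(1+\frac1t\Big)\leq N\sum_{t\leq1/y_0}\frac{y_0}{t}+N\sum_{t>1/y_0}\frac1{t(t+1)}\leq2N\psi(y_0).$$
Hence the expectation of $\sum_sw(\pi_i(s)-s)$ is at most $Ny_0\log4+4N\psi(y_0)\leq6N\psi(z_i/N)$. Sum over $i$ and choose a sequence $(r_t)$ for which the sum is at most its expectation.
\end{proof}

\subsection{Splitting necklaces with control on the positions}

A \textbf{necklace} with $d$ colours is a step function from a real interval to $\{1,\ldots,d\}$. We use the following theorem.

\begin{theorem*}[Stromquist, Woodall~\cite{SW}]
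Given $d\geq2$ atomless probability measures on a circle and $t\in[0,1]$, there is a union of at most $d-1$ arcs which has measure $t$ for each of them.
\end{theorem*}

By gluing its ends, we see that a finite union of intervals of a necklace has a subset containing the proportion $t$ of each of its colours, delimited by at most $2d$ new cuts. Iterating, we can divide it into $q$ parts with prescribed proportions, using at most $2dq$ new cuts.

\begin{lemma}\label{lemNecklace}
For every $d\geq1$ and $\eta>0$, there are integers $R$ and $M$ with the following property. Let $m\geq1$ and consider a random necklace on $[0,Rm)$ with $d$ colours, drawn from a finite set of necklaces. Then there is a map $\rk\colon\Z\to\{1,2,\ldots,+\infty\}$, injective where it is finite, and each necklace has a family of disjoint subsets, called \textbf{shares}, such that:
\begin{enumerate}
\item the expected number of shares is at least $(1-\eta)Rm$;
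\item each share has length $1$, is a union of at most $M$ intervals, and contains the colours in the same proportions as the whole necklace;
\item for each share $\tau$, there is an integer $j(\tau)$ such that $\int_\tau\rk(\lfloor s\rfloor-j(\tau))\,\mathrm{d}s\leq M$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemNecklace}]
Let $r_{k,l}$, for $0\leq k<R$ and $l\geq1$, be independent and uniform in $\{0,\ldots,m-1\}$. List the integers $km-r_{k,l}$ and $(k+1)m-r_{k,l}$ by increasing $l$, and let $\rk(i)$ be the first position of $i$ in this list. These two integers have rank at most $2Rl$. By Fubini's theorem, it suffices to treat a fixed necklace, the expectation in the first item being over the $r_{k,l}$.

For a set $E$, let $v(E)\in\R^d$ be the vector of the lengths of its colours, minus its length times the vector of proportions of the whole necklace. We look for sets with $v(E)=0$. The vectors $v_i=v([i,i+1))$, for $0\leq i<Rm$, sum to zero. We write $\avg$ for the average over $i$. On the dual of their span, $f\mapsto\avg|f(v_i)|$ is a norm. Use an Auerbach basis for this norm as coordinates on the span. Then
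\begin{equation}\label{eqAuerbach}
\avg\|v_i\|_1\leq d\quad\text{and}\quad\avg\langle x,v_i\rangle_+=\tfrac12\avg|\langle x,v_i\rangle|\geq\tfrac12\|x\|_\infty\quad\text{for all }x.
\end{equation}

Divide $[i,i+1)$ into $L_i=1+\lfloor\|v_i\|_1\rfloor$ parts with equal amounts of each colour, which we call \textbf{beads}. A bead $\beta$ satisfies $\|v(\beta)\|_1\leq1$, and $\avg L_i\leq d+1$. Writing $i=km+i'$ with $0\leq i'<m$, we put the $l$-th bead of $[i,i+1)$ in the \textbf{group} number $j=(i'+r_{k,l})\bmod m$.

Fix $j$. Each pair $(k,l)$ contributes at most one bead to this group, and these contributions are independent. Each bead belongs to the group with probability $1/m$. So if $F$ is a function on the beads with $|F|\leq1$, its sum over the group has mean $\frac1m\sum_\beta F(\beta)$ and variance at most $(d+1)R$. Apply Chebyshev's inequality to the constant $1$, to the coordinates of $v(\beta)$, and to $\langle x,v(\beta)\rangle_+$ for $x$ in a $\frac1{16(d+1)}$-net of the unit sphere of $\|\cdot\|_\infty$. By~\eqref{eqAuerbach}, with probability at least $1-C(d,\eta)/R$, the group has at most $2(d+1)R$ beads and satisfies
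$$\Big\|\sum_\beta v(\beta)\Big\|_1\leq\frac{\eta R}{32}\quad\text{and}\quad\sum_\beta\langle x,v(\beta)\rangle_+\geq\frac R4\quad\text{for all }x\text{ in the net}.$$
We then say that the group is good.

For a good group, the last sum is at least $R/8$ on the whole unit sphere. This sum is the support function of the convex set $\sum_\beta[0,1]v(\beta)$, which therefore contains the ball of radius $R/8$ for $\|\cdot\|_1$. Hence $\sum_\beta v(\beta)=\sum_\beta t_\beta v(\beta)$ for some $t_\beta\in[0,\eta/4]$. (If the span is $\{0\}$, take $t_\beta=0$.) Remove from each bead $\beta$ the proportion $t_\beta$ of each colour. What is left of the group has vector exactly zero. We divide it into shares of length $1$ and vector zero, and a remainder of length less than $1$. For these shares, we put $j(\tau)=j$.

The length of a group has mean $R$ and variance at most $R$. By the Cauchy--Schwarz inequality, the groups which are not good have expected total length at most $m\sqrt{2C(d,\eta)R}$. In the good groups, we lose a total length at most $\eta Rm/4+m$. For $R$ large enough in terms of $d$ and $\eta$, the expected number of shares is thus at least $(1-\eta/2)Rm$.

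We have made at most $C(d)Rm$ cuts in total, so at most $2C(d)Rm/M$ shares have more than $M$ intervals. A point $s\in[i,i+1)$ which lies in a share $\tau$ satisfies $\rk(\lfloor s\rfloor-j(\tau))\leq2RL_i$. So the integrals in the third item sum to at most $2R(d+1)Rm$, and at most $2R(d+1)Rm/M$ of them exceed $M$. We discard these two kinds of shares. For $M$ large enough in terms of $d$, $\eta$ and $R$, there are at most $\eta Rm/2$ of them.
\end{proof}

\subsection{Coupling words of almost maximal entropy}

Let $p$ be a positive probability vector on a finite alphabet $\mathsf A$, let $G\subset\mathsf A$ and $\rho=p(G)$. Let $\ell=Km$ and $N=J'\ell$, where $K,m,J'$ are positive integers. As above, the cells of $\{0,\ldots,N-1\}$ are the intervals $[j\ell,(j+1)\ell)$. We denote by $n_a(U,C)$ the number of occurrences of the letter $a$ in a word $U$ at the positions of $C$.

\begin{lemma}\label{lemCombs}
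Let $U$ and $V$ be random words in $\mathsf A^N$ whose laws have relative entropy at most $DN$ with respect to $p^{\otimes N}$. Assume that, in both words, the frequency of each letter $a$ in each cell is within $\zeta$ of $p_a$. Let $L>e$. Then there are a partition of each cell into sets of $K$ points, called \textbf{combs}, and a coupling of $U$ and $V$ such that:
\begin{enumerate}
\item the differences between two points of a same comb take at most $3K^2$ values in total;
\item the quantity $\disc(U,V)=\sum_{C}\sum_{a\in G}|n_a(U,C)-n_a(V,C)|$, where $C$ ranges over the combs, satisfies
$$\frac{\E\,\disc(U,V)}{N}\leq\frac{4D}{\log L-1}+\frac{3\rho L}{\sqrt K}+2|G|\Big(\zeta+\frac1{\sqrt\ell}\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemCombs}]
Let $r_0,\ldots,r_{K-1}$ be independent and uniform in $\{0,\ldots,m-1\}$. The combs of the $j$-th cell are the sets
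$$\{j\ell+km+((x+r_k)\bmod m)\mid0\leq k<K\},\qquad0\leq x<m.$$
The first item holds for every choice of the $r_k$. It suffices to prove the second on average over this choice.

We use the coupling by soft local times~\cite{PT}. For each comb $C$ and each $a\in\mathsf A$, take an independent Poisson counting process $\Pi_{C,a}$ of rate $1$ on $\R_+$, with a cursor initially at $0$. Let $f_i(a)$ be the conditional probability that $U_i=a$ given $U_0,\ldots,U_{i-1}$. We generate the letters of $U$ in increasing order of $i$. If $i\in C$, we move the cursors of the processes $\Pi_{C,a}$ at speeds $f_i(a)$, until one of them reaches a new jump. We let $U_i$ be the corresponding letter, and $e_i$ the elapsed time.

By lack of memory, conditionally on the previous steps, $U_i$ has law $f_i$ and $e_i$ is an independent exponential variable of mean $1$. So $U$ has the right law, the $e_i$ are independent of $U$, and $(U,(e_i))$ is independent of $(r_k)$. The final position of a cursor is
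$$\Theta_{C,a}=\sum_{i\in C}e_if_i(a),\quad\text{and}\quad n_a(U,C)=\Pi_{C,a}(\Theta_{C,a}).$$

We generate $V$ from the same Poisson processes, with new cursors starting at $0$ and ending at $\Theta'_{C,a}$. Both $\Theta_{C,a}$ and $\Theta'_{C,a}$ are integrable stopping times for $\Pi_{C,a}$, in the filtration enlarged by $(r_k)$ and all the other processes. Optional stopping at their minimum and at their maximum gives
\begin{equation}\label{eqStop}
\E|n_a(U,C)-n_a(V,C)|=\E|\Theta_{C,a}-\Theta'_{C,a}|\leq\E|\Theta_{C,a}-Kp_a|+\E|\Theta'_{C,a}-Kp_a|.
\end{equation}

Let $\Theta^+_{C,a}$ be the part of the sum $\Theta_{C,a}$ coming from the $i$ such that $f_i(a)>Lp_a$. The function $\chi(x)=x\log x-x+1$ is non-negative, and is at least $x(\log L-1)$ for $x\geq L$. By the chain rule, the relative entropy of $U$ equals $\sum_{i,a}p_a\E\,\chi(f_i(a)/p_a)$. Hence
\begin{equation}\label{eqTrunc}
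\sum_{C,a}\E\,\Theta^+_{C,a}\leq\frac{DN}{\log L-1}.
\end{equation}

Conditionally on $(U,(e_i))$, the variable $\Theta_{C,a}$ is a sum of $K$ independent terms. Its mean is $\bar\Theta=\frac1m\sum_ie_if_i(a)$, where $i$ ranges over the cell containing $C$. Bounding the variance of the terms with $f_i(a)\leq Lp_a$, and using $\E\,e_i^2=2$, we get
$$\E|\Theta_{C,a}-\bar\Theta|\leq\sqrt{2K}\,Lp_a+2\,\E\,\Theta^+_{C,a}.$$
The variables $e_if_i(a)-1_{U_i=a}$ are martingale differences of variance at most $1$. With the assumption on the frequencies, this gives
$$\E|\bar\Theta-Kp_a|\leq\frac{\sqrt\ell}{m}+\frac{\zeta\ell}{m}=K\Big(\frac1{\sqrt\ell}+\zeta\Big).$$
Sum these two bounds over $a\in G$ and over the $N/K$ combs, and do the same for $V$. The result follows from~\eqref{eqStop}, \eqref{eqTrunc} and $2\sqrt2\leq3$.
\end{proof}

\end{document}
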